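\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\mathbf{w}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
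\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\title[Persistence of rolls under space-time white noise]{Persistence of rolls in the Swift--Hohenberg equation with space-time white noise -- Long-range order in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the anisotropic Swift--Hohenberg equation with additive space-time white noise near its first instability, on the unbounded three-dimensional domain $\R\times\Z^2$. Modulation equations describe such systems for a finite slow time, and leave open whether the pattern survives the noise for ever. We prove that it does. For weak noise there is a circle of spatially periodic invariant measures, and the stationary solutions stay close to a fixed roll pattern in mean square, uniformly in space and time. Thus the continuous translation symmetry is spontaneously broken, and the noise does not destroy the bifurcation. No restriction is placed on dislocations.

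The equation has no internal phase symmetry and is not reflection positive in the direction of the pattern. Our main tool is a variance estimate for gradient fields with sparse non-convex defects, which we apply to the positions of the rolls in two independent samples.
\end{abstract}

\maketitle

\section{Introduction}

We ask whether the periodic pattern that appears at a change of stability survives additive noise when both the domain and the time interval are unbounded. On a bounded domain, non-degenerate noise makes the invariant measure unique, so that in this sense no bifurcation is left. On an unbounded domain the standard tool is the modulation equation, but its approximation theorems are limited to finite slow times. Moreover, white noise produces large excursions somewhere at every moment, and these create and remove rolls.

We consider the anisotropic Swift--Hohenberg equation
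\begin{equation}\label{e:SH}
\partial_t u=-(1+\partial_x^2)^2u+\kappa\eps^2\Delta_yu+\nu\eps^2u-u^3+\sigma\eps^{3/2}\xi,
\qquad (x,y)\in\R\times\Z^2 .
\end{equation}
Here $\nu,\kappa>0$, $\Delta_y$ is the lattice Laplacian, and the $\xi(\cdot,\cdot,y)$ are independent space-time white noises. The scaling is that of Bianchi and Bl\"omker~\cite{BB16}, in which both the noise and the instability enter the modulation equation. Our main result, Theorem~\ref{thm:main}, states that for small $\sigma$ and then small $\eps$ there is a wave number $k\approx1$ and a stationary solution with
\[
\sup_{t,x,y}\ \E\,\big|u(t,x,y)-\eps\sqrt{4\nu/3}\,\sin(kx)\big|^2\le\eta\,\eps^2 ,
\]
where $\eta>0$ is arbitrary. Its translates give a circle of distinct invariant measures.

The symmetry that is broken is the continuous one in $x$. The two transverse directions are discretised, with a mesh of the order of the coherence length. This is an ultraviolet cut-off: with continuous $y$ the equation needs renormalisation, and we do not treat that case. The Mermin--Wagner and Landau--Peierls heuristics predict that the result fails with fewer transverse directions, and also for the isotropic equation in three dimensions.

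\subsection{Previous results}

Without noise, the Ginzburg--Landau approximation goes back to \cite{CE90,KSM92} and the nonlinear stability of rolls to \cite{Sch96}. The effect of noise at the onset of convection was discussed in \cite{HS92}. With space-time white noise the approximation was proved on large intervals by Bl\"omker, Hairer and Pavliotis~\cite{BHP05}. On the line it was proved for the linear equation in \cite{BB16}, and for the cubic equation by Bianchi, Bl\"omker and Schneider~\cite{BBS19}. Logioti and Schneider~\cite{LS26} treat an anisotropic equation in higher dimensions, on tori of size $O(1/\eps)$ and with regular noise. These approximation results hold for times of order $\eps^{-2}$. For infinite times, additive noise is known to destroy the bifurcation in several settings \cite{CF98,BBY16}. We know of no earlier proof that a pattern of the Swift--Hohenberg equation persists under white noise.

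In statistical mechanics the question is that of positional order at positive temperature. Continuous symmetry breaking for lattice spins is known from infrared bounds \cite{FSS76}, duality \cite{FS82} and renormalisation \cite{Bal98}. Solids with dislocations are treated in \cite{BCHMR19,GT22}, for models whose elastic energy is exactly quadratic, so that elastic waves and dislocations decouple. Non-convex elastic energies without dislocations are treated by renormalisation in \cite{AKM16}. In \eqref{e:SH} both difficulties are present, and there is no reference lattice for the rolls.

\subsection{Ginzburg--Landau vs Swift--Hohenberg}

The modulation equation of \eqref{e:SH} has an exact phase symmetry and is reflection positive in all directions. Equation \eqref{e:SH} has neither property. It is reflection positive in $y$, but the resulting infrared bound is not integrable in two dimensions. Since the volume is infinite, errors that are small per unit volume cannot be neglected. We therefore use the modulation equation only locally, and turn all errors into defects. There are four steps.

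\begin{itemize}
\item \emph{Defects are rare.} Reflections in $y$ turn a defect into a plane of defects, whose cost can be estimated crudely.
\item \emph{Counting the rolls.} We label the rolls outside the dislocation loops. Their positions form a lattice field with an exact shift symmetry and with the Ginzburg--Landau energy away from the defects.
\item \emph{Large strain.} This field satisfies a hard constraint at every site. We remove the constraint by adding fictitious configurations, whose weight is borrowed from the defects.
\item \emph{Two samples.} We condition on the union of the defects of two independent samples. The difference of the two fields then has mean zero by symmetry. Its variance is small, because the law becomes log-concave once large neighbourhoods of the defects are integrated out.
\end{itemize}

Several ideas are taken from elsewhere. Pairs of samples are used in \cite{vdB93,She05}, and multiscale decompositions of defects in \cite{FS81}. The coupling of Langevin dynamics is that of \cite{FuS97}, and hole filling is due to Widman~\cite{Wid71}. The third step combines Lipschitz truncation \cite{AF84} with an idea close to Balaban's large field operation \cite{Bal98}.

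\subsection{Structure of the paper}

Section~\ref{sec:set} introduces the Gibbs measure and rescales it. Section~\ref{sec:var} contains the key technical result, which is independent of the equation. Section~\ref{sec:main} states the main results and derives the invariant measures from long-range order on tori. Sections~\ref{sec:pei}--\ref{sec:ghost} provide the estimates on defects, and Section~\ref{sec:end} combines them to prove long-range order.

\section{The Gibbs measure}\label{sec:set}

\subsection{Notation and Definition}

Let $L^2_*$ be the $L^2$-space on $\R\times\Z^2$ with weight $(1+x^2+|y|^2)^{-2}$. Equation \eqref{e:SH} is well posed in $L^2_*$. The energy method of \cite[Section 3]{BBS19} applies unchanged, as $\Delta_y$ is a bounded operator. It also gives continuous dependence on the initial condition in $L^2_*$ and on the stochastic convolution in the weighted $L^4$-space. Hence, if periodic initial conditions with diverging periods converge in law in $L^2_*$, then the solutions with periodised noise converge in law to the solution of \eqref{e:SH}.

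We fix $\nu,\kappa>0$ and put
\[
\rho=\sqrt{4\nu/3},\qquad \beta=\rho^2/\sigma^2,\qquad \ell=2\pi\lfloor 1/(2\pi\eps)\rfloor ,
\]
so that $\eps\ell\to1$. Parameters are always chosen in the following order: $\beta$ large, then a mesh number $N$ large, then $\eps$ small, then an even integer $L$ large. Constants $c,C$ do not depend on these four. \emph{With high probability} means with probability tending to one as $L\to\infty$.

Let $\LL=(\Z/L\Z)^3$. Distances are taken in the maximum norm, and $B(S,R)$ is the closed $R$-neighbourhood of a point or set $S$. Two sites of $\LL$ are \emph{adjacent} if their distance is at most $20$. Connectedness in $\LL$ refers to this relation.

\subsection{Rescaling}

Put $U=u/(\eps\rho)$ and $X=x/\ell$, and define the amplitude
\[
A(X,y)=(\partial_xU+iU)(\ell X,y)\,e^{-i\ell X}.
\]
Then $U=\operatorname{Im}(Ae^{i\ell X})$ and $\partial_XA=\ell e^{-i\ell X}(1+\partial_x^2)U$. We work on the torus $X\in\R/L\Z$, $y\in(\Z/L\Z)^2$, and write $\langle\cdot\rangle$ for the spatial mean. The circles $\{y=\text{const}\}$ are called \emph{chains}. On the torus \eqref{e:SH} is a gradient system. It is reversible with respect to the measure $\mu_L$ with formal density $e^{-\beta\cH}$ (see \cite{DPZ96}), where
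\[
\cH=\sum_y\int\frac{|\partial_XA|^2}{\eps\ell}+\eps\ell\Big(\kappa|\nabla_yU|^2+\frac{2\nu}3U^4-\nu U^2+\frac\nu4\Big)\d X .
\]
Precisely, let $\mathsf G$ be the centred Gaussian measure with energy $\beta\cH_0$, where
\[
\cH_0=\sum_y\int\frac{|\partial_XA|^2}{\eps\ell}+4\eps\ell\,U^2\d X .
\]
Then $\mu_L\propto e^{-\beta\cV}\mathsf G$ with $\cV=\cH-\cH_0$. The integrand of $\cV$ is bounded below. The energy of the modulation equation is
\begin{equation}\label{e:GL}
\sum_y\int2|\partial_XA|^2+\frac\kappa2|\nabla_yA|^2+\frac\nu4(|A|^2-1)^2\d X .
\end{equation}

\subsection{The linear part}

The next lemma is a static counterpart of the linear theory of \cite{BB16}.

\begin{lemma}\label{lem:lin}
Under $\mathsf G$ the chains are independent, and the following holds on each chain.
\begin{enumerate}
\item[(a)] $\E|A(X)|^2\le C/\beta$ and $\E|A(X)-A(X')|^2\le C|X-X'|/\beta$.
\item[(b)] The values $A_j$ at cyclically ordered points have density $\mathcal Z^{-1}\prod_jk_j(A_j,A_{j+1})$, where $\mathcal Z\le C$ does not depend on the points. Given these values, the pieces in between are independent Gaussian bridges. Kernels and bridges depend only on their interval and are covariant under translations of $U$. For lengths at least $1/2$ and end values bounded by $2$ we have $k_j\le e^{C\beta}$. If the length is also at most $3$, the mean of the bridge is $C$-Lipschitz.
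\item[(c)] Let $\eps\to0$ and let the length tend to $1$. The kernel, and the mean and covariance functions of the bridge, converge uniformly in the position of the interval and in bounded end values. The limit of kernel times bridge law is
\[
\frac{2e\beta}\pi\exp\Big(-2\beta|A_1-A_0|^2-2\beta\int_0^1|A|^2\Big)
\]
times the law of the planar Brownian bridge with variance parameter $1/(4\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega^4=1+4\eps^2$ and $\mathsf d^2=2\omega^2-2$. Then $|\omega^2-k^2+i\mathsf dk|^2=(1-k^2)^2+4\eps^2$. So $U$ is the periodic solution of $U''+\mathsf dU'+\omega^2U=\sqrt{\eps/(2\beta)}\,\dot W$ in the variable $x$. Equivalently,
\[
\mathrm dA=-e^{-i\ell X}\big[\mathsf d\ell\operatorname{Re}(Ae^{i\ell X})+(\omega^2-1)\ell\operatorname{Im}(Ae^{i\ell X})\big]\d X+\sqrt{\tfrac{\eps\ell}{2\beta}}\,e^{-i\ell X}\d W .
\]
The coefficients are bounded, $\mathsf d\ell\to2$ and $(\omega^2-1)\ell\to0$. By averaging, the fundamental matrix and the covariance converge, uniformly on bounded intervals, to those of $\mathrm dA=-A\d X+(4\beta)^{-1/2}\d\mathcal W$ with a planar Brownian motion $\mathcal W$. In particular the monodromy matrix $\mathsf M$ is small for large $L$. This gives (a).

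The law of the periodic solution is the cyclic product of the transition kernels $p_j$, divided by $\mathcal Z=|\det(1-\mathsf M)|^{-1}$. Put $k_j=p_j\exp(2\beta|A_{j+1}|^2-2\beta|A_j|^2)$. Then (b) follows from Gaussian conditioning, and (c) from Girsanov's formula for the limit equation.
\end{proof}

\section{Variance estimates for general gradient fields with sparse defects}\label{sec:var}

\subsection{Sparse sets}

Let $L_k=\beta^{M^k}$ for $k\ge0$, where $M$ is a large constant.

\begin{defi}
A set $S\subset\LL$ is \emph{$b$-sparse} if it is a union of sets $S_k$, its \emph{levels}, indexed by the $k$ with $L_{k+1}\le L$, such that $|S_k\cap B(x,L_{k+1})|\le L_k^b$ for all $x$.
\end{defi}

Only finitely many exponents $b$ occur below, and none depends on $M$ or $\beta$. We take $M$ large compared with all of them, and often just say \emph{sparse}. A sparse set has at most $L^3/\beta$ sites. Sparseness is preserved by subsets, by unions of two sets, and by preimages under $C$-Lipschitz maps that are at most $C$-to-one.

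A connected set $P$ is covered by $1+C|P|/R$ balls of radius $R$. Hence
\begin{equation}\label{e:count}
|P\cap S_j|\le L_j^b\,(1+C|P|/L_{j+1}).
\end{equation}

\begin{lemma}\label{lem:sparse}
If a random set satisfies $\P(T\subset S)\le e^{-c\beta|T|}$ for all $T\subset\LL$, then $S$ is $5$-sparse with high probability.
\end{lemma}

\begin{proof}
Let $S^0=S$, let $S^{k+1}$ be the set of $x\in S^k$ with $|S^k\cap B(x,2L_{k+1})|>L_k^5$, and put $S_k=S^k\setminus S^{k+1}$. The sets $S_k$ satisfy the required bound.

The $0$-witness of $x$ is $\{x\}$. A $(k+1)$-witness of $x$ is a union of $k$-witnesses of $\lceil L_k\rceil$ points of $B(x,2L_{k+1})$ at mutual distance above $6L_k$. By induction a $k$-witness of $x$ lies in $B(x,3L_k)$, so these unions are disjoint. Every $x\in S^k$ has a $k$-witness contained in $S$. Let $p_k$ be the sum of $e^{-c\beta|T|}$ over the $k$-witnesses $T$ of a point. Then $p_{k+1}\le((5L_{k+1})^3p_k)^{\lceil L_k\rceil}$. Since $p_0\le L_1^{-4}$, induction gives $p_{k+1}\le e^{-L_k}\le L_{k+2}^{-4}$. For the largest $k$ with $L_k\le L$ we obtain $\P(S^k\ne\emptyset)\le L_{k+1}^3e^{-L_{k-1}}\to0$.
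\end{proof}

\begin{lemma}\label{lem:enl}
Let $S$ be $b$-sparse and $T\supset S$. Suppose that every component $P$ of $T$ satisfies $|P|\le n\sum|P'|^n$, with the sum over the components $P'\subset P$ of $S$. Then $T$ is sparse, with an exponent depending only on $b$ and $n$, and with every component in a single level.
\end{lemma}

\begin{proof}
If $j$ is the highest level met by $P'$, then summing \eqref{e:count} gives $|P'|\le4L_j^b$. If $k$ is the highest level met by $P$, then
\[
|P|\le n\sum_{j\le k}(4L_j^b)^nL_j^b\,(1+C|P|/L_{j+1}).
\]
The coefficient of $|P|$ on the right is below $1/2$, so $|P|\le L_k^{b(n+1)+1}$. We put $P$ in level $k$. At most $CL_k^b$ such components meet a ball of radius $L_{k+1}$.
\end{proof}

\subsection{Stopping balls}

Let $m\ge0$ be a function on $\LL$ or on $(\R/L\Z)^3$ with $m\ge1$ on its support. In the second case we assume that the support is a union of unit cubes. For $x$ in the support, the \emph{stopping radius} $R(x)$ is the least $R\in\{1,2,4,\dots\}$ such that $R\ge L$ or the mean of $m$ over $B(x,R)$ is at most $1$. The \emph{stopping ball} is $B(x,100R(x))$. It is determined by the values of $m$ inside it.

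\begin{lemma}\label{lem:stop}
Let $T$ be a subset of the support, and let $\Omega$ be the union of its stopping balls.
\begin{enumerate}
\item[(a)] The volume of $\bigcup_{x\in T}B(x,200R(x))$ is at most $C\int_\Omega m$.
\item[(b)] If $x_0\notin\Omega$, then $\int_{T\cap B(x_0,R)}m\le CR^3$ for all $R\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By minimality, the mean of $m$ over $B(x,R(x))$ is at least $c$. So (a) follows from Vitali's covering lemma. In (b), every $x\in T\cap B(x_0,R)$ has $R(x)<\min(R,L)$, so the mean over $B(x,R(x))$ is at most $1$. By Besicovitch's lemma a subfamily of these balls with bounded overlap covers $T\cap B(x_0,R)$.
\end{proof}

\subsection{The variance estimate}

Consider spins $\phi_v=(\theta_v,a_v)\in\R^2\times\cK$ for $v\in\LL$. Here $\cK$ is a convex body of diameter at most $1$ in a Euclidean space of any dimension. It carries a probability measure $\pi$ with a smooth positive log-concave density. The field $\theta$ is defined modulo constants, and may have prescribed increments around the torus. Let $Q_v=v+\{0,1\}^3$. Let $|\nabla\theta|_v^2$ be the sum of the squared increments along the edges of $Q_v$. We call $|\nabla\theta|_v$ the \emph{strain} at $v$. For a variation $\psi=(\psi^\theta,\psi^a)$ put
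\[
|\psi|_v^2=|\nabla\psi^\theta|_v^2+\sum_{x\in Q_v}|\psi^a_x|^2 .
\]
A function of the spins is \emph{shift invariant} if it does not change when a constant is added to $\theta$.

\begin{thm}\label{thm:var}
Let $H_v$ be smooth shift invariant functions of the spins in $Q_v$ with
\[
c_*\beta|\psi|_v^2\le D^2H_v(\psi,\psi)\le C_*\beta|\psi|_v^2 .
\]
Let $Z$ be $b$-sparse, with every component in a single level. For each component $P$, of level $k$, let $V_P\ge0$ be a bounded shift invariant function of the spins in $P$ that vanishes unless $\osc_P\theta\le L_k^b$. Consider a probability measure proportional to
\[
e^{-\sum_vH_v}\prod_PV_P\ \prod_v\mathrm d\theta_v\,\pi(\mathrm da_v).
\]
If $M$ and then $\beta$ are large in terms of $b,c_*,C_*$, there is a set $\cI$ of at most $L^3/\beta$ sites such that $\Var(\theta_v-\theta_{v'})\le C/\beta$ for all $v,v'\notin\cI$.
\end{thm}

No convexity or smallness is assumed for the $V_P$.

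\begin{proof}
We call the components of $Z$ \emph{defects}. Let $R_k=L_k^{b'}$, where $b'=b'(b,c_*,C_*)$ is chosen in Step 3. Put $\cI_k=\bigcup_{j\le k}B(Z_j,R_j)$ and $\cI=\bigcup_k\cI_k$. For large $M$ we have $|\cI|\le L^3/\beta$. The components of $\cI_k$ are called \emph{islands}. By \eqref{e:count}, as in Lemma~\ref{lem:enl}, an island whose highest level is $j$ has at most $L_j^{3b'+b+1}$ sites. In particular its diameter is below $L_{j+1}/10$.

Let $I$ be an island of $\cI_k$. Let $\bar I$ be the set of $v$ with $Q_v\cap I\ne\emptyset$, and let $\zeta$ denote the spins of these cubes that lie outside $I$. Define
\[
e^{-F_I(\zeta)}=\int e^{-\sum_{v\in\bar I}H_v}\prod_PV_P\ \prod_{v\in I}\mathrm d\theta_v\,\pi(\mathrm da_v),
\]
where $P$ runs over the defects in $I$ of level at most $k$. A variation is \emph{rigid} if $\psi^\theta$ is constant and $\psi^a=0$ on each of these defects. For a variation of $\zeta$, let $\cD_I$ be the minimum of $\sum_{v\in\bar I}|\psi|_v^2$ over its rigid extensions to $I$. The minimiser has $\psi^a=0$ in $I$. We claim that
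\begin{equation}\label{e:ind}
c_k\beta\,\cD_I\le D^2F_I\le C_*\beta\,\cD_I,\qquad c_k=c_*-\sum_{j\le k}L_j^{-2}\ge c_*/2 .
\end{equation}

This implies the theorem. Indeed, the marginal outside $\cI$ is then log-concave, and the Hessian of its energy is at least $c_*\beta/2$ times the minimum of $\sum_v|\psi|_v^2$ over all extensions to $\cI$. On the three-dimensional torus $|\psi^\theta_v-\psi^\theta_{v'}|^2\le C\sum_x|\nabla\psi^\theta|_x^2$. The Brascamp--Lieb inequality \cite{BL76} gives the result.

For the upper bound in \eqref{e:ind}, translate the integration variables along the minimiser. This changes neither $V_P$ nor $\pi$, and the second derivative of a free energy is at most the mean of the second derivative of the energy. We prove the lower bound by induction, with $\cI_{-1}=\emptyset$. We may assume that $I$ contains a defect of level $k$.

\emph{Step 1: freezing the core.} An island of $\cI_{k-1}$ in $I$ is \emph{intact} if its distance from $Z_k$ exceeds $20$. The \emph{core} consists of the defects of level at most $k$ in $I$ that lie in no intact island. It has at most $L_k^{b+2}$ sites, and $B(x,R_k/2)\subset I$ for every site $x$ of the core.

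On a core defect $P$, write the spins as a common shift $t_P\in\R^2$ of $\theta$ plus a shape whose $\theta$-part vanishes at one site. Let $s$ collect all shapes. Then
\[
e^{-F_I(\zeta)}=\int e^{-F(s,\zeta)}V(\mathrm ds),
\]
where the measure $V$ contains the factors $V_P$ and $\pi$ of the core. It is supported in a convex set on which $|s|_\infty\le CL_k^b$.

After integrating out the intact islands $I'$, the function $F(s,\zeta)$ is the free energy of a system whose variables are the $t_P$ and the spins at the remaining sites. Its energy $\mathsf H$ is the sum of the $F_{I'}$ and of the remaining $H_v$. By induction $\mathsf H-\frac12c_{k-1}\beta\cD_I(\zeta)$ is jointly convex in these variables and $\zeta$. By Pr\'ekopa's theorem (see \cite{BL76}),
\begin{equation}\label{e:prek}
D^2_\zeta F(s,\zeta)\ge c_{k-1}\beta\,\cD_I .
\end{equation}

\emph{Step 2: the boundary has little influence on the core.} Fix $s$ and two boundary values $\zeta,\zeta'$. Run the Langevin dynamics of the two systems with the same noise and with normal reflection at $\partial\cK$, and take a stationary version of the pair. Let $\psi$ be the difference, extended into the intact islands by the minimisers of $\cD_{I'}$. Let $\mathbf a$ be the mean of $D^2\mathsf H$ over the segment between the two configurations. The drift due to $\pi$ and the reflection are monotone at each site.

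Let $\bar\psi$ be the minimiser of $\cD_I(\zeta-\zeta')$. Stationarity of $|\psi-\bar\psi|^2$, summed over the variables, gives $\E\,\mathbf a(\psi,\psi-\bar\psi)\le0$. Hence
\begin{equation}\label{e:tot}
\E\sum_{v\in\bar I}|\psi|_v^2\le C\cD_I(\zeta-\zeta').
\end{equation}

Fix a site $x$ of the core and put $e(R)=\E\sum_{v\in B(x,R)}|\psi|_v^2$. An \emph{obstacle} is a core defect, or an intact island together with its boundary sites. Take a connected set with $n'$ sites that consists of $n$ single sites and of some obstacles. By \eqref{e:count} these obstacles have at most
\[
L_k^{b+2}+\sum_{j<k}L_j^{3b'+2b+2}(1+Cn'/L_{j+1})\le2L_k^{b+2}+n'/10
\]
sites, and hence at most $3L_k^{b+2}+n/4$. Let $L_k^{b+3}\le R\le R_k/10$. Applied to balls, the bound shows that at least half of $B(x,R)$ is free of obstacles. Applied to paths, it shows that $B(x,2R)$ stays at distance $cR$ from the complement of $B(x,3R)$ when every obstacle is collapsed to a point. So there is a $C/R$-Lipschitz cut-off $\chi$ that equals $1$ on $B(x,2R)$, vanishes outside $B(x,3R)$, and is constant on every obstacle.

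Let $\bar m$ be the $\chi$-weighted mean of $\psi^\theta$ over the variables, viewed as a constant variation of $\theta$. Stationarity of $\sum\chi|\psi-\bar m|^2$ gives $\E\,\mathbf a(\psi,\chi(\psi-\bar m))\le0$. A term of $\mathsf H$ on which $\chi$ is constant contributes $\chi$ times its part of $\mathbf a(\psi,\psi)$. Every other term is some $H_v$ with $v\in B(x,4R)\setminus B(x,R)$. It contributes in addition an error of at most $C\beta R^{-1}|\psi|_v\max_{Q_v}|\psi-\bar m|$. The inequalities of Cauchy--Schwarz and Poincar\'e give
\[
e(R)\le C\big(e(4R)-e(R)\big)^{1/2}e(4R)^{1/2}.
\]
Therefore $e(R)\le(1-c)\,e(4R)$. Iterating and using \eqref{e:tot}, we find $\alpha=\alpha(c_*,C_*)>0$ with
\begin{equation}\label{e:decay}
e(L_k^{b+3})\le CL_k^{-\alpha(b'-b-3)}\,\cD_I(\zeta-\zeta').
\end{equation}

\emph{Step 3: releasing the core.} The derivative $D_sF$ is the mean of $D_s\mathsf H$, and involves only the $H_v$ that touch the core. We compare its values at $\zeta$ and $\zeta'$ by \eqref{e:decay}, and integrate along the segment from $s$ to $s'$. This gives
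\begin{multline*}
|F(s,\zeta)-F(s',\zeta)-F(s,\zeta')+F(s',\zeta')|\\
\le C\beta L_k^{2b+2-\alpha(b'-b-3)/2}\,\cD_I(\zeta-\zeta')^{1/2}\le L_k^{-1}\cD_I(\zeta-\zeta')^{1/2},
\end{multline*}
if $b'$ is large, because $\beta\le L_k$. So the variance of $D_\zeta F$ under any law of $s$ is at most $L_k^{-2}\cD_I$. Now $D^2F_I$ is the mean of $D_\zeta^2F$ minus the variance of $D_\zeta F$, both under the conditional law of $s$. With \eqref{e:prek} this proves \eqref{e:ind}.
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{Long-range order on large tori}

\begin{thm}\label{thm:lro}
For every $\eta>0$ there is $\sigma_0>0$ such that for every $\sigma\in(0,\sigma_0]$ there is $\eps_0>0$ with the following property. Let $\eps\in(0,\eps_0]$ and let $L$ be even and large. With $\mu_L$-probability at least $1-\eta$ there are $p\in\frac{2\pi}L\Z$ with $|p|\le\eta$ and $\varphi\in\R$ such that
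\[
\big\langle|A-e^{i(pX+\varphi)}|^2\big\rangle\le\eta .
\]
\end{thm}

The point is that $\eps_0$ does not depend on $L$. The proof is completed in Section~\ref{sec:end}.

\subsection{Persistence of rolls}

\begin{thm}\label{thm:main}
For all $\nu,\kappa,\eta>0$ there is $\sigma_0>0$ such that for every $\sigma\in(0,\sigma_0]$ there is $\eps_0>0$ with the following property. For $\eps\in(0,\eps_0]$ there are a number $k$ with $|k-1|\le\eta\eps$ and an invariant probability measure $\mu$ of \eqref{e:SH} on $L^2_*$ such that:
\begin{enumerate}
\item[(a)] $\mu$ is invariant under translations in $y$ and under $x\mapsto x+2\pi/k$;
\item[(b)] the stationary solution satisfies $\E|u(t,x,y)-\eps\rho\sin(kx)|^2\le\eta\eps^2$ for all $t,x,y$;
\item[(c)] the translates of $\mu$ by $x_0\in[0,2\pi/k)$ are pairwise distinct invariant measures.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to prove this for small $\eta$ and with $C\eta$ in place of $\eta$. Let $\hat A(p)=\langle Ae^{-ipX}\rangle$. A translation by $x_0$ multiplies it by $e^{i(1+p/\ell)x_0}$, so its law is rotation invariant. We apply Theorem~\ref{thm:lro} with $\eta^2/4$. There are at most $L$ possible values of $p$, so one of them, $p_L$, satisfies $\mu_L(|\hat A(p_L)-1|\le\eta)\ge c\eta/L$. Put
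\[
g=\big(1-|\hat A(p_L)-1|/(2\eta)\big)_+,\qquad \mu_L^*=g\,\mu_L/\mu_L(g),\qquad k_L=1+p_L/\ell .
\]
The measure $\mu_L^*$ has the symmetries in (a) with $k=k_L$. Since $\mu_L^*\le L^2\mu_L$, Proposition~\ref{prop:pei}(b) below shows that the $\mu_L^*$-mean of $\langle|A|^2\rangle$ is at most $1+\eta$. Hence the mean of
\[
\langle|A-e^{ip_LX}|^2\rangle=\langle|A|^2\rangle+1-2\operatorname{Re}\hat A(p_L)
\]
is at most $C\eta$. By the symmetries, the squared $H^1$-norm of $U-\sin(k_Lx)$ over any period of any chain has mean at most $C\eta$. So the $\mu_L^*$ are tight in $L^2_*$. Let $(\mu,k)$ be a limit point of $(\mu_L^*,k_L)$. It satisfies (a). The bound in (b) follows by lower semicontinuity and Sobolev's inequality.

For invariance, start the dynamics on the torus from $\mu_L$. For a linear functional $(f,u)$, reversibility and the spectral theorem give
\[
\E|(f,u(t))-(f,u(0))|^2\le t\sigma^2\eps^3\|f\|_{L^2}^2 .
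\]
Now $\hat A(p_L)$ is $i(k_L+1)$ times a normalised Fourier coefficient of $U$. Therefore $\E|g(u(t))-g(u(0))|=O(L^{-3/2})$ for fixed $t,\eps,\sigma,\eta$, while $\mu_L(g)\ge c\eta/L$. For every $F$ with $|F|\le1$ it follows that
\[
\frac{\E\,g(u(0))F(u(t))}{\mu_L(g)}=\frac{\E\,g(u(t))F(u(t))}{\mu_L(g)}+O(L^{-1/2})=\mu_L^*(F)+O(L^{-1/2}).
\]
Taking $F$ continuous and $L\to\infty$ shows that $\mu$ is invariant. By (b), the periodic function $\E u(t,\cdot,y)$ has a non-zero first Fourier coefficient. This gives (c).
\end{proof}

\begin{remark}
For $\nu<0$ the dynamics is a contraction in $L^2$ with a slowly varying weight, so the invariant measure is unique. The passage from one state to a circle of states, known from the deterministic equation, therefore persists with noise.
\end{remark}

\section{Defect estimates -- 1: Defects are rare}\label{sec:pei}

A \emph{block} is a set $\square(X,y)=[X,X+1]\times(y+\{0,1\}^2)$. It is \emph{$\delta$-bad} if $\sup_\square|A-e^{i\varphi}|>\delta$ for every $\varphi\in\R$. A site $(n,y)\in\LL$ is \emph{rough} if two conditions hold. First, $|A|\le2$ over $[n-1,n+2]$ on the chain $y$ and on its four neighbours. Second, $|A(X,y)-A(X',y)|>N^{-1/4}$ for two points of this interval with $|X-X'|\le2/N$.

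\begin{prop}\label{prop:pei}
For every $\delta>0$ there is $c>0$ such that, with the parameters chosen as in Section~\ref{sec:set}, the following holds for all $T\subset\LL$.
\begin{enumerate}
\item[(a)] $\mu_L(\square(v)\text{ is $\delta$-bad for all }v\in T)\le e^{-c\beta|T|}$.
\item[(b)] Under any probability measure $\mathsf P\le L^2\mu_L$, the mean of $\langle(|A|-1)^2\rangle$ is at most $\delta$.
\item[(c)] $\mu_L(\text{all sites of $T$ are rough})\le e^{-c\beta|T|}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: energies.} Let $f$ be real and in $H^2$ on each chain, with amplitude $A_f$. Let $\cH_n(f)$ and $\cV_n(f)$ be $L^{-2}$ times the contributions of the layer $n\le X\le n+1$ to $\cH$ and $\cV$. Put
\[
E_n(f)=L^{-2}\sum_y\int_n^{n+1}|\partial_XA_f|^2+|\nabla_yA_f|^2+(|A_f|-1)^2+(|f|-1)_+^4\d X .
\]
For every $\eta>0$ and small $\eps$, with $c,C$ independent of $\eta$,
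\begin{equation}\label{e:HE}
cE_n(f)-\eta\le\cH_n(f)\le CE_n(f)+\eta .
\end{equation}
To see this, let $m$ be the integral of $|\partial_XA_f|^2+f^4$ over a unit segment. Integration by parts gives $\|A_f\|_{H^1}^2\le C(1+m)$. If $m$ exceeds a large constant, the single-chain terms of both energies are comparable to $m$. A bond touching such a segment contributes between $0$ and $C$ times the larger of its two values of $m$. On the other segments, and on bonds between them, we may replace $f^2$, $f^4$ and $|\nabla_yf|^2$ by $\frac12|A_f|^2$, $\frac38|A_f|^4$ and $\frac12|\nabla_yA_f|^2$ with error $O(1/\ell)$. This proves \eqref{e:HE}.

For a field $G$ put $\cN_n=L^{-2}\sum_y\sup_{[n,n+1]}(|A_G|^2+|A_G|^4)$. Young's inequality gives
\begin{equation}\label{e:young}
|\cV_n(f+G)-\cV_n(f)|\le\eta(1+E_n(f))+C_\eta\cN_n .
\end{equation}

\emph{Step 2: gluing.} Fix a small $\tau>0$ and let $n_0=\lceil\tau^{-1/4}\rceil$. The plane $X=n$ is \emph{quiet} if there is $f$ with $A_f(n,\cdot)=A(n,\cdot)$ and $E_{n-1}(f)+E_n(f)\le\tau$. This depends only on $A(n,\cdot)$. A quiet plane can be joined to $\sin x$ within $n_0$ layers, in either direction, with $\sum E_j\le C\tau^{1/4}$.

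Indeed, let $\varphi_y$ be the argument of $A(n,y)$. The means over $y$ of $\sup_X|A_f-e^{i\varphi_y}|^2$ and of $|\nabla_ye^{i\varphi}|^2$ are at most $C\tau$. Averaging over the position of the branch cut, we find a bounded branch for which the mean of $|\nabla_y\varphi|^2$ is at most $C\sqrt\tau$. In the first layer we pass from $f$ to $\sin(x+\varphi_y)$ with a smooth cut-off. We continue with $\sin(x+\chi(X)\varphi_y)$, where $\chi$ decreases smoothly from $1$ to $0$ over the other layers. For small $\eps$ the cost is at most $C(\tau+1/n_0+n_0\sqrt\tau)$.

\emph{Step 3: entropy.} Let $J$ be the whole circle, or an interval of length at least $2n_0$ with quiet end planes. Let $\mu_J$ and $\mathsf G_J$ be the laws on $J$ given $A$ on the end planes, and restrict all energies to $J$. Let $f_0$ be the mean of $\mathsf G_J$, and let $G$ have the centred law. By Lemma~\ref{lem:lin}(a), $\E\cN_n\le C/\beta$. There is a constant $F$ such that for every probability measure $\mathsf P$
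\[
F+\beta^{-1}\Ent(\mathsf P|\mu_J)=\cH_0(f_0)+\beta^{-1}\Ent(\mathsf P|\mathsf G_J)+\mathsf P(\cV).
\]
Take for $\mathsf P$ the law of $G$ plus the function from Step 2. The Cameron--Martin formula, \eqref{e:HE} and \eqref{e:young} give $F\le CL^2(\tau^{1/4}+\eta|J|)$ for large $\beta$.

By Talagrand's transport inequality \cite{Tal96,FU04}, any $\mathsf P$ of finite entropy is the law of $f+G$, for a random $f$ with $\beta\,\E[\cH_0(f)-\cH_0(f_0)]\le\Ent(\mathsf P|\mathsf G_J)$. Hence
\begin{equation}\label{e:ent}
\frac{\Ent(\mathsf P|\mu_J)}{\beta L^2}\ge c\,\E\sum_{[n,n+1]\subset J}E_n(f)-C\tau^{1/4}-C\eta|J| .
\end{equation}
With $J$ the whole circle this proves (b).

\emph{Step 4: proof of (a).} The measure $\mu_L$ has a symmetric nearest neighbour interaction in $y$. So it is reflection positive for the reflections in $y$ through sites. The chessboard estimate \cite{FILS78} bounds the probability of an intersection of events, one for each square $y+\{0,1\}^2$, by the product of the $L^2$-th roots of the probabilities of the disseminated events. Thus it suffices to show the following for $S\subset\Z/L\Z$. The probability that all blocks $\square(n,y)$ with $n\in S$ are $\delta$-bad is at most $e^{-c\beta L^2|S|}$.

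For $n\in S$ take the smallest interval with quiet end planes that contains $[n-n_0,n+1+n_0]$, or the whole circle if there is none. Let $J$ be a component of the union of these intervals. Suppose that it contains $j\ge1$ layers of $S$ and $j'$ planes that are not quiet. Then $|J|\le j'+(2n_0+4)j$.

If all blocks of $f+G$ in layer $n$ are $\delta$-bad, then $E_n(f)\ge c\delta^2-C\cN_n$. If an interior plane $n$ is not quiet, then testing with $f+\operatorname{Im}(A_G(n,y)e^{ix})$ gives $E_{n-1}(f)+E_n(f)\ge c\tau-C\cN_n$. We apply \eqref{e:ent} to $\mu_J$ conditioned on the event that the $j$ layers are bad and $j'\ge|J|-(2n_0+4)j$. Choosing first $\tau$ and then $\eta$ small, we see that this event has probability at most $e^{-c\beta L^2|J|}$.

Different components are independent given the end planes. There are at most $C^n$ possible unions of total length $n$, and $n\ge|S|$. Summing proves (a).

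\emph{Step 5: proof of (c).} Condition on everything outside the segment $(n-1,n+2)\times\{y\}$. Assume that the end values and the neighbouring segments are bounded by $2$. The conditional law then has density at most $e^{C\beta}$ with respect to the Gaussian bridge. By Lemma~\ref{lem:lin} the bridges are tight in $C^{1/3}$, uniformly in $\eps$. For large $N$ the site is therefore rough with conditional probability at most $e^{-\beta}$. We apply this successively to $c|T|$ well separated sites of $T$.
\end{proof}

\section{Defect estimates -- 2: Counting the rolls}\label{sec:lag}

We use constants $0<\delta_1<\delta$ and $\Lambda>1$ that depend only on $\nu$ and $\kappa$. The small constant $\delta$ is fixed in this section, and the other two in Section~\ref{sec:ghost}.

\subsection{Holes and the phase}

Extend $A$ to $(\R/L\Z)^3$ by bilinear interpolation in $y$. Take the union of the convex hulls of all $\frac1{10}$-bad blocks $\square(X,y)$, with $X$ real. The components $\mathfrak c$ of its closed $3$-neighbourhood are called \emph{clusters}. Writing $|\mathfrak c|$ for the volume, put
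\[
m=\sum_{\mathfrak c}|\mathfrak c|\,\mathbf 1_{B(\mathfrak c,|\mathfrak c|)} .
\]
Let $\Omega$ be the closure of the union of the stopping balls of $m$. Suppose that all components of $\Omega$ have diameter at most $L/10$. A \emph{hole} is such a component together with the cavities that it encloses. The \emph{exterior} is the complement of the holes. Its preimage in $\R^3$ is connected.

The construction commutes with translations in $X$. Moreover, a component of $\Omega$ is determined by the bad blocks inside it, because it contains all the stopping balls used to define it.

\begin{lemma}\label{lem:lift}
On the exterior in $\R^3$ the argument of $A$ has a continuous lift $\vartheta$, unique up to $2\pi\Z$. It satisfies $|\vartheta(\mathsf x)-\vartheta(\mathsf x')|\le C(1+|\mathsf x-\mathsf x'|)$.
\end{lemma}

\begin{proof}
On the edges of $\Z^3$ let $\alpha$ be the increment of $\arg A$, taken in $[-\pi,\pi]$. Then $\mathrm d\alpha/2\pi$ is a bounded closed integer $2$-form supported on faces of bad blocks. Its part in a cluster $\mathfrak c$ is dual to a sum of closed loops of total length at most $C|\mathfrak c|$. Spanning these loops inside their bounding box, as in \cite{FS82}, we write this part as $\mathrm dk_{\mathfrak c}$. The integer $1$-form $k_{\mathfrak c}$ is supported in $B(\mathfrak c,|\mathfrak c|)$ and bounded by $C|\mathfrak c|$.

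Hence $\alpha-2\pi\sum k_{\mathfrak c}=\mathrm d\vartheta$ for a lift $\vartheta$ on $\Z^3$, with $|\mathrm d\vartheta|\le C(1+m)$. A unit cube that meets the exterior is not bad, and all $k_{\mathfrak c}$ vanish on it. So $\vartheta$ extends continuously to these cubes. By Lemma~\ref{lem:stop}(b), the mean of $|\mathrm d\vartheta|$ over any ball centred in the exterior is at most $C$. Poincar\'e's inequality on dyadic balls around $\mathsf x$ and $\mathsf x'$ gives the bound.
\end{proof}

We have $\vartheta(\mathsf x+Le_i)=\vartheta(\mathsf x)+2\pi\w_i$ for a \emph{winding vector} $\w\in\Z^3$. Let $\cE$ be the event that the diameter bound holds and $|\w|\le\delta L/1000$. From now on we work on $\cE$.

\subsection{Markers and spins}

For $v=(n,y)\in\Z^3$ let $t_v=\lfloor\w\cdot v/L\rfloor$. The \emph{marker} $v$ is the exterior point $(X_v,y)$, if there is one, with
\[
\ell X_v+\vartheta(X_v,y)=\ell n+2\pi t_v .
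\]
It is an upcrossing zero of $U$. It is unique, because two solutions would be within distance $C/\ell$, and $\ell X+\vartheta$ has derivative $\ell$ at every zero of $U$. With $\theta_v=\vartheta(X_v,y)$ we have
\begin{equation}\label{e:X}
X_v=n-(\theta_v-2\pi t_v)/\ell .
\end{equation}
So the markers descend to the torus with labels in $\LL$, and $\theta$ has increments $2\pi\w$ around it. Adding a constant to $\theta$ now corresponds to an exact symmetry, namely a translation.

Lifts that differ by a multiple of $\ell L+2\pi\w_1$ give the same markers on the torus. We choose one of the $\ell L/2\pi+\w_1$ classes of lifts uniformly at random.

By Lemma~\ref{lem:lift}, $\theta$ is $C$-Lipschitz where it is defined. On each nearest neighbour component of missing markers, we define $\theta$ as the smallest $C$-Lipschitz extension of its boundary values plus independent uniform variables on $[0,1]$. If there is no marker at all, we use an affine function in place of the extension. Now all strains are at most a constant $K$. Formula \eqref{e:X} defines $X_v$ for all $v$, and the map $v\mapsto(X_v,y)$ changes distances by a factor $1+O(1/\ell)$.

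The \emph{cell} $v$ is the segment from $X_v$ to $X_{v+e_1}$, parametrised affinely by $s\in[0,1]$. Suppose that both its markers exist. Write $A_v=(1+r_v)e^{i\theta_v}$ for the value of $A$ at the marker $v$. Write the piecewise linear interpolation of $A$ at the points $s=j/N$ as
\begin{equation}\label{e:interp}
\bar A_v(s)=(1-s)A_v+sA_{v+e_1}+e^{i\theta_v}z_v(s).
\end{equation}
Put $a_v=(r_v,z_v)$, with the norm $|a|^2=r^2+\|z\|_{L^2}^2$, and let
\[
\cK=\{|r|\le\delta,\ \|z\|_\infty\le\delta\},\qquad
\pi(\mathrm da)\propto\mathbf 1_\cK\,(1+r)\,e^{-\beta(2\|z'\|_{L^2}^2-\|z\|_{L^2}^2)}\d a .
\]
The probability measure $\pi$ is log-concave. A cell is \emph{tame} if both its markers exist, it lies in the exterior, $a_v\in\cK$, and $|A-\bar A_v|\le N^{-1/4}$ on it. For all other cells we let $a_v$ be an independent sample of $\pi$. This defines the spins $\phi_v=(\theta_v,a_v)$ on all of $\LL$.

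\subsection{The local energy and the marks}

Insert \eqref{e:interp} into the Ginzburg--Landau energy \eqref{e:GL}, and subtract $\sum_v(2\|z_v'\|^2-\|z_v\|^2)$. The result is $\sum_vh_v$, where $h_v$ depends on the spins in $Q_v$ and consists of three parts:
\begin{itemize}
\item a quarter of $2|A_{x+e_1}-A_x|^2+\frac\nu4\int_0^1(|\bar A_x|^2-1)^2$ for each of the four cells $x$ along $Q_v$;
\item half of $\frac\kappa2\int_0^1|\bar A_x-\bar A_{x'}|^2$ for each of the four bonds between these cells;
\item an eighth of $\|z_x\|^2$ for each $x\in Q_v$.
\end{itemize}
The function $h_v\ge0$ is shift invariant and vanishes at $\phi=0$. Its quadratic Taylor polynomial $h_v^{(2)}$ controls in turn the $z_x$, the increments along the chains, the $r_x$, and the transverse increments of $\theta$. So it is comparable to $|\phi|_v^2$, uniformly in $N$. For $a\in\cK$ and strain at most $2\delta$, the Hessian of $h_v-h_v^{(2)}$ is $O(\delta)$.

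Take a smooth cut-off $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Take a smooth convex $\Phi$ with $\Phi''\le1$, $\Phi=0$ on $[0,\delta_1/2]$, and $\Phi(t)\ge t^2/100$ for $t\ge\delta_1$. Define
\[
\tilde h_v=h_v^{(2)}+\chi(|\nabla\theta|_v/\delta)\,(h_v-h_v^{(2)})+\Lambda\Phi(|\nabla\theta|_v),\qquad g_v=e^{-\beta\tilde h_v}.
\]
For small $\delta$, for all $\theta$ and all $a\in\cK$,
\begin{equation}\label{e:conv}
c|\psi|_v^2\le D^2\tilde h_v(\psi,\psi)\le C\Lambda|\psi|_v^2,\qquad\tilde h_v\ge\Lambda\Phi(|\nabla\theta|_v).
\end{equation}
Moreover $\tilde h_v\ge h_v$ for strain at most $\delta_1$, with equality for strain at most $\delta_1/2$. We also take $\delta$ so small that cells with $a\in\cK$, $|A-\bar A|\le N^{-1/4}$ and strains at most $\delta$ cannot form a $\frac1{10}$-bad block.

We now compare this with the true weights. By Rice's formula \cite[Chapter 6]{AW09} and Lemma~\ref{lem:lin}(b), the $\mathsf G$-expectation of a sum over ordered tuples of upcrossings on a chain is the integral with respect to
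\begin{equation}\label{e:rice}
\mathcal Z^{-1}\prod_jk_j(A_j,A_{j+1})\,(1+r_j)\d r_j\;\ell\d X_j
\end{equation}
and to the bridges. For markers, $\ell\d X_v=\mathrm d\theta_v$ by \eqref{e:X}.

Multiply \eqref{e:rice} by $e^{-\beta\cV}$. For a tame cell we use the reference measure $\mathrm d\theta_v\,\pi(\mathrm da_v)$, times the law of $A-\bar A_v$ given the interpolation points and given the bound $N^{-1/4}$. The density then has one factor for each cell. It has one factor for each bond $(v,v+e_i)$, $i=2,3$, in which the interaction is integrated over the cell $v$. Call $v$ \emph{regular} if all cells in $B(v,3)$ are tame. We distribute the factors over the cubes in the same proportions as the terms of $h_v$, and call $f_v$ the share of a regular $v$.

Let first $\eps\to0$ and then $N\to\infty$. Neighbouring cells are aligned up to $O(1/\ell)$. Replacing $A$ by $\bar A$ changes $\cV$ by $O(N^{-1/4})$ per cell, and then the oscillating terms average out. The Gaussian factors converge by Lemma~\ref{lem:lin}(c), and the conditional probability of the bound $N^{-1/4}$ tends to one. All this is uniform over tame cells. So we can choose $N$ and then $\eps$ such that
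\begin{equation}\label{e:approx}
e^{-q}\le\frac{f_v}{c_0\,e^{-\beta h_v}}\le e^q,\qquad q=e^{-\beta}.
\end{equation}
Here $c_0=\frac{4e\beta\delta}\pi\,\E\big[e^{\beta\|z\|^2};\|z\|_\infty\le\delta\big]$, where $z$ is the interpolated Brownian bridge. Thus $|\log c_0|\le C\beta$ uniformly in $N$.

We define a random set $D\subset\LL$ of \emph{marks}. Every site that is not regular is marked. The regular sites are left unmarked independently, with probabilities
\[
e^{-2q}c_0\,g_v\,\mathbf 1_{\{|\nabla\theta|_v\le\delta_1\}}/f_v .
\]
By \eqref{e:approx} this is at most $e^{-q}$. It is at least $e^{-3q}$ if the strain is at most $\delta_1/2$.

\begin{prop}\label{prop:rep}
\begin{enumerate}
\item[(a)] Given $\cE$ and $\w$, the law of $(D,\phi)$ is proportional to
\begin{equation}\label{e:rep}
\prod_{v\notin D}g_v\mathbf 1_{\{|\nabla\theta|_v\le\delta_1\}}\ \prod_PW_P(\phi)\ \prod_v\mathrm d\theta_v\,\pi(\mathrm da_v),
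\end{equation}
where $P$ runs over the components of $D$. The function $W_P$ is shift invariant, depends only on the spins in $P^+=B(P,10)$, and vanishes unless all strains on $P$ are at most $K$. We have $0\le W_P\le e^{C\beta|P|}$. If all cubes contained in $P^+$ have strain at most $\delta$, then $W_P\ge e^{-C\beta|P|}$. The constants $C$ and $K$ do not depend on $\delta_1$ or $\Lambda$.
\item[(b)] With high probability $\cE$ holds and $D$ is sparse.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix $D$, the set of existing markers and the set of tame cells. We apply \eqref{e:rice} to the existing markers on each chain. The sum over tuples of zeros carries the condition that these zeros are exactly the markers of a lift, and that the tame cells are the prescribed ones. The probability of each class of lifts depends only on $\w$. We claim that the condition factorises over the components of $D$.

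A cell $v$ that is not tame has $B(v,3)\subset D$. Every cell that meets a hole is of this kind, and $\Omega$ is a union of large cubes. So every hole lies among the cells of a single component $P$. Consider the pieces of chains with labels in $P^+$. Call them \emph{consistent} if the following holds for the holes computed from these pieces alone. The holes meet only the cells prescribed not to be tame, and satisfy the diameter bound. Outside them the argument of $A$ has a continuous lift for which the markers and the tame cells are the prescribed ones. Consistency is invariant under translation of the pieces, and it is necessary.

Conversely, suppose that the pieces of every $P^+$ are consistent. Suppose also that the remaining cells satisfy $a\in\cK$ and $|A-\bar A|\le N^{-1/4}$, and that the strain is at most $\delta_1$ outside $D$. Every block either lies in the pieces of one $P^+$, or is not bad by the choice of $\delta$. The holes computed for different $P$ are disjoint. Since stopping balls are determined from inside, they are exactly the holes of the whole configuration. On tame cells a lift is determined by $\theta$, so the local lifts agree on overlaps. They form a continuous lift on the exterior with the prescribed markers. This proves the claim.

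For $v\notin D$, the product of $f_v$ and the probability of not being marked is $e^{-2q}c_0$ times the factor in \eqref{e:rep}. In particular it does not depend on $A-\bar A$. Every other factor involves only the pieces of one $P^+$. This includes the probabilities of being marked and the densities of the filled-in spins. We define $W_P$ by integrating these factors over everything in $P^+$ except the spins, summing over the choices of existing markers and tame cells, and dividing by $(e^{-2q}c_0)^{|P|}$. We put $W_P=0$ if some $v\notin P$ with $Q_v\subset P^+$ has strain above $\delta$. This proves \eqref{e:rep}.

For the upper bound, there are at most $4^{|P|}$ choices. At a marker $|r|\le\frac1{10}$, so every kernel is at most $e^{C\beta}$, and so is every factor of a tame cell. A chain without markers contributes $\mathcal Z\le C$. Bridges are probability measures, the filled-in spins have density at most $1$, and the integrand of $\cV$ is bounded below. For the lower bound we keep only the term in which all cells are tame. It is consistent by the choice of $\delta$. Each $v\in P$ is marked with probability at least $1-e^{-q}$, and so contributes at least $e^{-C\beta}$ by \eqref{e:approx}.

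(b) Let $S\subset\LL$ be the set of sites that are rough or whose block is $\delta'$-bad, where $\delta'$ is a small multiple of $\delta_1$. By Proposition~\ref{prop:pei} and Lemma~\ref{lem:sparse}, $S$ is sparse with high probability. Every $\frac1{10}$-bad block lies within distance $2$ of $S$. By Lemma~\ref{lem:stop}(a), a component of $\Omega$ has volume at most $C\sum|\mathfrak c|^4$, summed over its clusters. We apply Lemma~\ref{lem:enl} once for $\Omega$ and once more for the cavities. It follows that the diameter bound holds, and that the set $S'$ of lattice points within distance $10$ of $S$ or of a hole is sparse.

A Lipschitz extension of $\vartheta$ to the lattice has mean gradient $2\pi\w/L$. Its gradient is at most $C\delta'$ outside $S'$. So $|\w|\le C(\delta'+1/\beta)L$, and $\cE$ holds.

If the lattice point nearest to $(X_v,y)$ is not in $S'$, then $v$ is regular and has strain at most $\delta_1/2$. Such sites are marked independently with probability at most $3q$, so Lemma~\ref{lem:sparse} applies to their marks. The other sites form a preimage of $S'$, which is sparse.
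\end{proof}

\section{Defect estimates -- 3: Large strain}\label{sec:ghost}

Theorem~\ref{thm:var} does not allow the indicator functions in \eqref{e:rep}. We remove them without changing the law of the spins outside the marks. The winding vector is fixed throughout this section.

Consider a set $D'\subset\LL$ and arbitrary spins $\phi$. A \emph{ghost} is a site $v\notin D'$ with strain above $\delta_1$. We use stopping balls for two functions. For sites of $D'$ we use $m=\lambda^{-1}\mathbf 1_{D'}$, with a small constant $\lambda$. For ghosts we use the function that equals $\delta_1^{-2}|\nabla\theta|_v^2$ on ghosts and zero elsewhere, and we write $R(v)$ for its stopping radius.

For $T\subset\LL$ let $[T]$ be the smallest superset of $T$ that contains the stopping ball of every site of $D'$ within distance $20$ of it. Put
\[
\Gamma=\bigcup_{v\text{ ghost}}[B(v,100R(v))] .
\]
The pair $(D',\phi)$ is \emph{admissible} if $[B(v,100R(v))]\subset B(v,200R(v))$ for every ghost $v$.

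\begin{prop}\label{prop:ghost}
For small $\delta_1,\lambda$ and large $\Lambda$ there are shift invariant functions $0\le W_P'\le W_P$ of the spins in $P^+$ with the following property. Let $(D',\phi')$ have the law proportional to
\begin{equation}\label{e:ext}
\mathbf 1_{\{\text{admissible}\}}\prod_{v\notin D'}g_v\ \prod_PW'_P\ \prod_v\mathrm d\theta_v\,\pi(\mathrm da_v),
\end{equation}
where $P$ runs over the components of $D'$. Then $(D',\phi')$ can be coupled with $(D,\phi)$ from \eqref{e:rep} so that $D=D'\cup\Gamma$ and $\phi'=\phi$ outside $D$.
\end{prop}

\begin{proof}
A component $\gamma$ of $\Gamma$ contains the stopping balls of all its ghosts and of all its sites of $D'$. No other ghost or site of $D'$ is adjacent to it. So $\gamma$ is generated by the configuration inside it, and admissibility is a separate condition in each $\gamma$. Conversely, configurations that generate mutually non-adjacent sets can be combined freely.

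For a connected set $\gamma$ let $\gamma^\circ=\{x:B(x,1)\subset\gamma\}$. By induction on $|\gamma|$ we define
\[
\mathcal M_\gamma=\sum_{D'\subsetneq\gamma}\int\mathbf 1_{\{\text{admissible},\ \Gamma=\gamma\}}\prod_{v\in\gamma\setminus D'}g_v\prod_{P}W'_P,
\qquad\overline W_\gamma=\int W_\gamma .
\]
Both integrals are over the spins in $\gamma^\circ$, and only ghosts in $\gamma$ are counted. We put $\mathcal M_\gamma=0$ if some $v\notin\gamma$ with $Q_v\subset\gamma^+$ has strain above $\delta_1$. We show below that
\begin{equation}\label{e:borrow}
\mathcal M_\gamma\le\overline W_\gamma ,
\end{equation}
and we set $W'_\gamma=(1-\mathcal M_\gamma/\overline W_\gamma)W_\gamma$, with $0/0=0$.

Now group the terms of \eqref{e:ext} according to $D=D'\cup\Gamma$. Each component $\gamma$ of $D$ is either a component of $D'$ or a component of $\Gamma$. After integration over $\gamma^\circ$ its total weight is $\int W'_\gamma+\mathcal M_\gamma=\overline W_\gamma$. There are no ghosts outside $D$. So $D$ and the spins outside $D$ have the same law as under \eqref{e:rep}, which gives the coupling.

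It remains to prove \eqref{e:borrow}. For a configuration that contributes to $\mathcal M_\gamma$, admissibility and Lemma~\ref{lem:stop}(a) give
\[
|\gamma|\le C\delta_1^{-2}\sum_{v\text{ ghost}}|\nabla\theta|_v^2 .
\]
All other sites have strain at most $K$. By \eqref{e:conv} and the upper bound on $W_P$, the integrand is at most
\[
\exp\Big((C-c\Lambda\delta_1^2)\beta|\gamma|-\sum_{v\in\gamma}|\nabla\theta|_v^2\Big).
\]
Integrating along a spanning forest and summing over $D'$ gives $\mathcal M_\gamma\le e^{(C-c\Lambda\delta_1^2)\beta|\gamma|}$.

Suppose that $\mathcal M_\gamma>0$, and take one contributing configuration. If $\gamma\ne\LL$, let $d_x=\lfloor\dist(x,\LL\setminus\gamma)/10\rfloor$, and let $\theta^*_x$ be the mean of $\theta$ over $B(x,d_x)$. Then $\theta^*=\theta$ outside $\gamma^\circ$. Within distance $50$ of the complement of $\gamma$ there are no ghosts and no sites of $D'$. So there the strain of $\theta$ is at most $\delta_1$. For neighbours $x,x'$ with $d_x\ge1$, the difference $|\theta^*_x-\theta^*_{x'}|$ is at most $C$ times the mean strain over $B(x,d_x+2)\subset\gamma$. We apply Lemma~\ref{lem:stop}(b) to both functions $m$, with $x_0$ the nearest site outside $\gamma$. It shows that this mean is at most $C(\delta_1+\lambda K)$.

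We fix $\delta_1$ and $\lambda$ so small that $\theta^*$ has strain at most $\delta/2$ on all cubes in $\gamma^+$. If $\gamma=\LL$ we take $\theta^*$ affine, which has the same property by the definition of $\cE$. Integrating over $|\theta_x-\theta^*_x|\le c\delta$ and over all $a_x$, for $x\in\gamma^\circ$, the lower bound of Proposition~\ref{prop:rep}(a) gives $\overline W_\gamma\ge e^{-C\beta|\gamma|}$. None of these constants depends on $\Lambda$. So \eqref{e:borrow} holds for large $\Lambda$.
\end{proof}

\section{Two samples}\label{sec:end}

Choose $\w$ according to its law under $\mu_L(\cdot\,|\cE)$. Given $\w$, take two independent copies of all the objects above, indexed by $i=1,2$. Each field has the law $\mu_L(\cdot\,|\cE)$. The difference $\psi=\theta_1-\theta_2$ is a function on $\LL$.

\begin{lemma}\label{lem:two}
Let $v,v'$ be independent uniform sites and let $\eta\in(0,1)$. Then
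\[
\limsup_{L\to\infty}\P(|\psi_v-\psi_{v'}|>\eta)\le C/(\beta\eta^2).
\]
\end{lemma}

\begin{proof}
With high probability $D_1\cup D_2$ is sparse, so it has at most $L^3/\beta$ sites. It therefore suffices to treat the fields $\theta_i'$ of Proposition~\ref{prop:ghost}.

Let $D''=D_1'\cup D_2'$. Call a pair $(x,R)$, with $R$ dyadic, \emph{critical} if $[B(x,100R)]\not\subset B(x,200R)$ when the closure is computed from $D''$. Put
\[
Z=B(D'',10)\cup\bigcup_{(x,R)\text{ critical}}B(x,300R).
\]
The closure is increasing in the set of marks. So admissibility of a copy can fail only at a ghost $x$ for which $(x,R(x))$ is critical. Whether it fails at a given pair $(x,R)$ is determined by the marks and spins in $B(x,300R)$.

We condition on $\w$, on $D''$, and on the integers $\lceil\osc_P\theta_1'+\osc_P\theta_2'\rceil$ for the components $P$ of $Z$ of diameter below $L/2$. In the product of two copies of \eqref{e:ext}, the sum over all $(D_1',D_2')$ with union $D''$ factorises over the components of $Z$. Hence the conditional law of $(\phi'_1,\phi'_2)$ has the form in Theorem~\ref{thm:var}, with $H_v=\beta\tilde h_v(\phi'_1)+\beta\tilde h_v(\phi'_2)$. The bounds on $D^2H_v$ hold by \eqref{e:conv}.

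We check that the remaining hypotheses hold whenever $D_1\cup D_2$ is sparse. The union of the stopping balls of $D''$ is sparse by Lemmas~\ref{lem:stop}(a) and~\ref{lem:enl}. If $(x,R)$ is critical, a component $P'$ of this union is within distance $20$ of $B(x,100R)$ and leaves $B(x,200R)$. Then $B(x,300R)\subset B(P',C|P'|)$. By Lemma~\ref{lem:enl}, $Z$ is sparse. So is $T=B(Z\cup D_1\cup D_2,20)$, with every component in a single level.

Let $P$ be a component of $Z$, and let $T'$ be the component of $T$ that contains it. The stopping ball of a ghost in $T'$ lies in $T'$. So all strains on $T'$ are at most $K+|T'|^{1/2}$, and the oscillations on $P$ are at most $C|T'|^2$. We give $P$ the level of $T'$. The hypotheses then hold with an exponent $b$ that does not depend on $M$ or $\beta$.

The existence of such levels is a property of the data on which we have conditioned. When it holds, Theorem~\ref{thm:var} bounds the conditional variance of $(\theta_1'-\theta_2')_v-(\theta_1'-\theta_2')_{v'}$ by $C/\beta$ for $v,v'\notin\cI$. The conditioning is symmetric in the two copies, so the conditional mean is zero. Chebyshev's inequality finishes the proof.
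\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lro}]
Let $\eta$ be small and $\beta$ large in terms of $\eta$. Put $A^\circ=A/|A|$. Choose independent uniform points $\mathsf x_1,\mathsf x_1'$ on the chains, and a uniform point $\mathsf x_2$ on the chain of $\mathsf x_1$. Let $\mathsf x_2'=\mathsf x_2+\mathsf x_1'-\mathsf x_1$. Given $\w$, the two fields are independent and translation invariant. Hence the normalised Fourier coefficients satisfy
\begin{equation}\label{e:four}
\E\Big[A_1^\circ(\mathsf x_1)\overline{A_1^\circ(\mathsf x_1')}\;\overline{A_2^\circ(\mathsf x_2)}A_2^\circ(\mathsf x_2')\Big]
=\E\sum_{p,p'}|\hat A_1^\circ(p,p')|^2|\hat A_2^\circ(p,p')|^2\le\E\max|\hat A_1^\circ|^2 ,
\end{equation}
where $p$ is dual to $X$ and $p'$ is dual to $y$.

Let $v,v'$ be the cells of the first copy that contain $\mathsf x_1,\mathsf x_1'$. Except with probability $C/\beta$, the point $\mathsf x_2$ has distance at least $3$ from the holes of the second copy. In that case choose uniformly one of the upcrossings of $U_2$ on its chain within distance $1$ of $\mathsf x_2$. Take for the second copy the class of lifts for which this zero is the marker $v$. There are at least $c\ell$ such upcrossings, so each class is chosen with probability at most $C/(\ell L)$. Cells have length at most $2$. Thus the joint law of the fields, the lifts and $v,v'$ is at most $C$ times the law in Lemma~\ref{lem:two}.

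With probability at least $1-C\eta$, the markers $v,v'$ therefore exist in both copies and $|\psi_v-\psi_{v'}|\le\eta$. By \eqref{e:X}, each of the four points is then within distance $5$ of the corresponding marker. By Proposition~\ref{prop:pei}(a), we may also assume that no block within distance $6$ of these points is $\eta$-bad. The product on the left of \eqref{e:four} is then $e^{i(\psi_v-\psi_{v'})}+O(\eta)$. We conclude that $\E\max|\hat A_1^\circ|^2\ge1-C\eta$.

By Markov's inequality and Proposition~\ref{prop:pei}(b), with $\mu_L$-probability at least $1-C\sqrt\eta$ there are $p,p',\varphi$ with
\[
\big\langle|A-e^{i(pX+p'\cdot y+\varphi)}|^2\big\rangle\le C\sqrt\eta ,
\]
and at least half of the blocks are not $\eta$-bad. The same mean square bound then holds on one such block, which forces $|p|\le C\eta^{1/4}$.

It remains to exclude $p'\ne0$. With $\beta'=\beta\kappa\eps\ell$, Gaussian domination in $y$ \cite{FSS76} states that for every $h$
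\[
\E\exp\big(2\beta'(\nabla_yh,\nabla_yU)\big)\le\exp\big(\beta'\|\nabla_yh\|^2\big),
\]
with the scalar product $\sum_y\int\mathrm dX$. Take for $h$ a small multiple of the sine or cosine of $(\ell+p)X+p'\cdot y$. The non-zero eigenvalues of $-\Delta_y$ are at least $c/L^2$, and the volume is $L^3$. So a given Fourier coefficient of $U$ with $p'\ne0$ exceeds $1/4$ in modulus with probability at most $4e^{-cL}$. There are at most $CL^3$ pairs $(p,p')$ with $|p|\le1$. Hence $p'=0$, up to an event whose probability tends to zero. As $\eta$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
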